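\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\g}{\mathfrak g}
\newcommand{\er}{\mathfrak e}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\sN}{\mathsf N}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\Div}{div}

\title[Recovery of Monge--Amp\`ere nonlinearities]{Inverse Problems for the Monge--Amp\`ere Equation: Unconditional Recovery of $C^{1,\alpha}$ Nonlinearities}
\author{Claude}
\date{Autonomous unpublished manuscript}

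\begin{document}

\begin{abstract}
We consider $\det D^2u=a(x,u,\nabla u)$ in a bounded domain of $\R^n$, $n\ge3$, with an unknown nonlinearity of class $C^{1,\alpha}$. We prove that the Cauchy data of solutions near one uniformly convex background, measured on a small boundary patch, determine the background and determine $a$ in a neighborhood of its $1$-jet. This removes the linear uniqueness, product-density, common-background and boundary compatibility hypotheses from a theorem of Uhlmann and Zimmermann, at their lowest regularity for $a$. The recent solutions of the anisotropic Calder\'on problem require smooth coefficients, so we prove a local uniqueness theorem for operators with H\"older drift and potential. Its gauge is then removed by a rigidity argument for Lipschitz contact transformations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^n$ be a bounded domain. We wish to recover the positive function $a$ in
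\begin{equation}\label{MA}
\det D^2u=a(x,u,\nabla u)\quad\text{in }\Omega
\end{equation}
from the Cauchy data of solutions close to one uniformly convex solution $\Phi$. Uhlmann and Zimmermann \cite{UZ} posed this problem for $a\in C^{1,\alpha}$. They showed that, under boundary compatibility conditions, the data determine the Dirichlet-to-Neumann map of
\[
L_\Phi v=\Div\bigl((\cof D^2\Phi)\nabla v\bigr)-\nabla_pa(x,\Phi,\nabla\Phi)\cdot\nabla v-\partial_za(x,\Phi,\nabla\Phi)v .
\]
For a general background, their main theorem recovers the first derivatives of $a$ along $j^1\Phi=(x,\Phi,\nabla\Phi)$ only if the inverse problem for $L_\Phi$ is uniquely solvable. The higher derivatives require in addition a common background and a density property for products of solutions. We show that for $n\ge3$ none of these hypotheses is needed.

\subsection{Main results}

\begin{theorem}\label{main}
Let $n\ge3$, $0<\alpha<1$, and let $\Omega\subset\R^n$ be a bounded connected $C^{2,\alpha}$ domain. For $j=1,2$ let $a_j\in C^{1,\alpha}(\overline\Omega\times\R\times\R^n)$ be positive. Let $\Phi_j\in C^{2,\alpha}(\overline\Omega)$ be uniformly convex solutions of \eqref{MA} for $a=a_j$, with the same boundary value $\phi$ and with $\partial_za_j(j^1\Phi_j)\ge0$. Let $\Gamma\subset\partial\Omega$ be a nonempty open set on which $\partial\Omega$ and $\phi$ are of class $C^{3,\alpha}$. Denote by $u_j^h$ the solution near $\Phi_j$ with boundary value $\phi+h$. Suppose that
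\begin{equation}\label{data}
\partial_\nu u_1^h=\partial_\nu u_2^h\quad\text{on }\Gamma
\end{equation}
for all sufficiently small $h\in C^{2,\alpha}(\partial\Omega)$ supported in $\Gamma$. Then $\Phi_1=\Phi_2$, and $a_1=a_2$ in an open neighborhood of $\{j^1\Phi_1(x):x\in\Omega\}$.
\end{theorem}

The domain need not be convex, and there is no growth or analyticity condition on $a_j$. One cannot expect more than a neighborhood of the background jet, since the data do not involve the values of $a_j$ elsewhere.

\begin{corollary}\label{cor}
Under the hypotheses of Theorem~\ref{main}, put $\Phi=\Phi_1=\Phi_2$.
\begin{enumerate}
\item[(i)] The derivatives $d^k_{(z,p)}a_j(j^1\Phi)$ agree for every order $k$ for which they exist.
\item[(ii)] If the $a_j$ are real analytic in $(z,p)$, then $a_1=a_2$. This includes $a_j=f_j(x)$ and the Gauss curvature nonlinearities $f_j(x)(1+|p|^2)^{(n+2)/2}$ with $f_j\in C^{1,\alpha}$.
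\item[(iii)] If $a_j=\rho_j^+(x)/\rho_j^-(p)$, then $\rho_1^+=c\rho_2^+$ in $\Omega$ and $\rho_1^-=c\rho_2^-$ in $\nabla\Phi(\Omega)$ for one constant $c>0$.
\end{enumerate}
\end{corollary}

Part (iii) treats the non-equilibrium transport states left open in \cite{UZ}. The theorem has three limitations. It does not cover $n=2$. It does not cover sources that are merely $C^{0,\alpha}$. On the measured patch it asks for one more derivative of $\partial\Omega$ and $\phi$ than the lowest case of \cite{UZ}.

The linearized operators have $C^{1,\alpha}$ principal part and H\"older lower order terms. Most of the work goes into the following theorem about such operators.

\begin{theorem}\label{lin}
Let $n\ge3$, and let $L_j=g_j^{ab}\partial_{ab}+b_j\cdot\nabla+q_j$ be real uniformly elliptic operators in a ball $B$ centered at $0$, with $g_j\in C^{1,\alpha}$ and $b_j,q_j\in C^{0,\alpha}$. Assume that $g_1$ is conformal to a metric which is $C^2$ in some $C^{2,\alpha}$ chart. Let $E\subset B$ be one side of a $C^2$ hypersurface through $0$, and let $L_1=L_2$ in $E$. Suppose that there are bounded operators $G_j$ on $L^2(B)$ such that
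\begin{enumerate}
\item[(G1)] $L_jG_jf=f$, and $G_jL_ju=u$ for compactly supported $u\in H^2(B)$;
\item[(G2)] $\|G_jf\|_{L^2(B_R)}\le CR^2\|f\|_{L^2}$ if $f$ is supported in $B_R$;
\item[(G3)] $G_1f=G_2f$ in $E$ if $f$ is supported in $E$.
\end{enumerate}
Then on some ball $B_c$ there are a $C^{2,\alpha}$ embedding $F$ and a positive $C^{2,\alpha}$ function $\mu$, with $F=\mathrm{Id}$ and $\mu=1$ in $E$, such that $v\mapsto\mu^{-1}v\circ F$ transforms $L_2$ into a positive multiple of $L_1$. The radius $c$ and the norms of $F,\mu^{\pm1}$ depend only on the bounds in the hypotheses.
\end{theorem}

The hypothesis on $g_1$ is automatic for \eqref{MA}, because the curvature of a Hessian metric involves only third derivatives of its potential.

The proof has three parts. First, local solutions of $L_1$ are transferred to solutions of $L_2$, and we show that this transfer has exponentially localized kernels at a small scale $r(y)$, provided that $|g_1-g_2|\ll r$. Second, such a localization implies $|g_1-g_2|\lesssim r^{1+\alpha/4}$, so that $r$ can be sent to zero. Third, the gauges at all nearby backgrounds fit together into one contact transformation, which the form of \eqref{MA} forces to be the identity.

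\subsection{Relation to earlier work}

For $a=f(x)$, smooth sources were recovered in the plane by Liimatainen and Lin \cite{LL}, and in all dimensions from large data by C\^arstea and Ghosh \cite{CG}. Uhlmann and Zimmermann \cite{UZ2} extended the large-data method to rough sources. Lin \cite{L1} studied the prescribed Gauss curvature equation.

The smooth anisotropic Calder\'on problem was solved in \cite{O}. C\^arstea, Feizmohammadi, Krupchyk and Uhlmann \cite{CFKU} simplified the proof and included smooth drifts and potentials; for smooth coefficients, Theorem~\ref{lin} is essentially their local theorem. We do not use their results, but we owe them our scheme. The transfer of solutions, the shrinking radius and the bootstrap on the metric discrepancy come from \cite{O}, as does the use of tensor tomography identities. The convexity of the distance of the negatively curved metric $r^{-2}g$ was exploited in \cite{CFKU}.

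Those proofs continue a Green kernel exactly up to small spheres, and need several derivatives of the discrepancy to be small. We use instead kernels of minimal norm, in the manner of H\"ormander's $L^2$ method \cite{H1}, for a weight with bounded gradient. Then only the size of the discrepancy enters the estimate.

Lin \cite{L2} applied \cite{CFKU} to smooth quasilinear equations and identified the gauge by commuting two variations of the background. Section~\ref{s6} uses this idea in a weak form, since our solution map has only one derivative. The algebraic fact behind the rigidity is related to the uniqueness of Lagrangian pairs of Ishikawa and Machida \cite{IM}.

\subsection{Structure of the article}

Section~\ref{s2} treats the linearization and boundary determination. Sections~\ref{s3}--\ref{s5} prove Theorem~\ref{lin}. Section~\ref{s6} proves Theorem~\ref{main} and Corollary~\ref{cor}.

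\medskip\noindent\textbf{Notation.} We write $B_R=B(0,R)$ and $\la t\ra=(1+|t|^2)^{1/2}$. The transpose for Lebesgue measure is $L^t$. Unmarked norms are $L^2$ norms. Tensors and lengths on a Riemannian manifold are measured in its metric.

\section{The linearized equation and boundary determination}\label{s2}

We use standard consequences of Carleman estimates \cite[\S17.2]{H2}. Solutions of elliptic equations with Lipschitz principal part and bounded lower order terms have the unique continuation property, also from Cauchy data. For every $\theta<1$ there are $\rho,C>0$ such that they satisfy
\begin{equation}\label{3b}
\|v\|_{B_{4\rho}}\le C\|v\|_{B_\rho}^\theta\|v\|_{B_1}^{1-\theta}.
\end{equation}
Chains of balls give H\"older propagation of smallness in connected sets. If $L$ is as in Theorem~\ref{lin}, then $L^tm=0$ has locally a positive solution $m\in C^{1,\alpha}$. The adjoint $L'=m^{-1}L^tm$ for the measure $m\,dx$ has the same principal part as $L$ and bounded drift. So the same facts hold for $L^t$.

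Assume the hypotheses of Theorem~\ref{main}. The map $u\mapsto a_j(\cdot,u,\nabla u)$ is $C^1$ from $C^{2,\alpha/2}$ to $C^{0,\alpha/2}$. As in \cite[\S2]{UZ}, the implicit function theorem makes $h\mapsto u_j^h$ a $C^1$ map into $C^{2,\alpha/2}(\overline\Omega)$. Its derivative $v_j^k$ in the direction $k$ has boundary value $k$ and solves the equation linearized at $u_j^h$,
\[
L_j^hv=\Div(\mathcal C_j\nabla v)-b_j\cdot\nabla v-q_jv=0,\qquad\mathcal C_j=\cof D^2u_j^h .
\]
Here $\Div\mathcal C_j=0$. From now on $h$ is small in $C_c^{3,\alpha}(\Gamma)$. Schauder estimates bound $u_j^h$ in $C^{3,\alpha}$ on compact subsets of $\Omega\cup\Gamma$. Differentiating \eqref{data} shows that $v_1^k$ and $v_2^k$ have the same Cauchy data on $\Gamma$ whenever $k$ is supported in $\Gamma$.

Push the boundary slightly outward over a small connected patch $\Gamma_0\Subset\Gamma$. This gives a $C^{2,\alpha}$ domain $\Omega^e=\Omega\cup\Gamma_0\cup E_0$ with a thin cap $E_0$. Extend $u_j^h,b_j,q_j$ to $E_0$ with the same regularity, keeping convexity and the lower bound of $q_j$. Since $q_j\ge-o(1)$ as $h\to0$, the extended operator has a Dirichlet inverse $G_j$. It is bounded from $H^{-1}$ to $H_0^1$, so (G2) holds about every interior point by Sobolev's inequality.

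\begin{lemma}\label{jets}
Let $x_0\in\Omega\cup\Gamma$. The $2$-jets at $x_0$ of the functions $v_j^k$, $k\in C_c^{3,\alpha}(\Gamma)$, fill the hyperplane $\{L_j^hv(x_0)=0\}$.
\end{lemma}

\begin{proof}
Choose the cap so that $x_0\in\Omega^e$. By freezing coefficients, solutions in a small ball about $x_0$ realize the hyperplane. By duality and unique continuation for the transpose, they are local limits of functions $G_jf$, with $f$ smooth and supported in a remote ball of $E_0$. The traces of these functions on $\partial\Omega$ are supported in $\overline{\Gamma_0}$, and can be approximated in $C^{2,\alpha/2}$ by elements of $C_c^{3,\alpha}(\Gamma)$.
\end{proof}

\begin{proposition}\label{bdry}
On $\Gamma$ the functions $u_1^h,u_2^h$ agree to third order, $b_1=b_2$, and $q_1=q_2$.
\end{proposition}

\begin{proof}
We use oscillating solutions as in \cite{Br}. Flatten the boundary near a point $0\in\Gamma$ by graph coordinates $(x',t)$ over its tangent plane. Suppose that $u_1^h,u_2^h$ agree to order $l+1$ on $\Gamma$, where $l\in\{0,1\}$; this is known for $l=0$. Then, near $0$,
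\[
D^2(u_2^h-u_1^h)=t^l(\sigma e_n\otimes e_n+o(1)),\qquad \mathcal C_2-\mathcal C_1=t^l(\sigma Q+o(1)).
\]
Here $Q$ is the cofactor matrix of the tangential Hessian, extended by zero, and $(\mathcal C_2-\mathcal C_1)\nu=0$ on $\Gamma$. We show that $\sigma=0$.

Take $\xi\ne0$ and a cutoff $\eta$, and put
\[
v_0=c_N\eta(\sqrt Nx)e^{N(i\xi\cdot x'-\lambda_1t)},\qquad\theta=c_N\eta(\sqrt Nx)e^{N(-i\xi\cdot x'-\lambda_2t)}.
\]
The $\lambda_j$ have positive real parts and make the exponentials solve the principal parts of $L_1^h$ and $L_2^h$, frozen at $0$. The constant $c_N$ makes $\|\nabla v_0\|=1$. By Hardy's inequality, $L_1^hv_0$ and $(L_2^h)^t\theta$ are $O(N^{-1/2})$ in $H^{-1}$. Let $v_j$ solve $L_j^hv_j=0$ with the trace of $v_0$. Then $\|v_1-v_0\|_{H^1}\lesssim N^{-1/2}$. As $w=v_1-v_2$ has zero Cauchy data on $\Gamma$,
\begin{equation}\label{ale}
\Bigl|\int\theta(L_2^h-L_1^h)v_1\Bigr|=|\la(L_2^h)^t\theta,w\ra|\lesssim N^{-1/2}\|w\|_{H^1}.
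\end{equation}
For $l=0$ the left side is $(c+o(1))|\sigma|+o(1)$ with $c>0$. Hence $\sigma=0$.

Thus the Hessians agree on $\Gamma$, and $a_1=a_2$ at the boundary jets of $u_1^h$, for all small $h$. By Lemma~\ref{jets}, these jets fill an open set of $(z,p)$ over each point of $\Gamma$. So $b_1=b_2$ and $q_1=q_2$ on $\Gamma$.

Now let $l=1$. The lower order coefficients differ by $O(t^\alpha)$, so the left side of \eqref{ale} is $N^{-1}(c|\sigma|+o(1))$ with $c>0$. The sequence $\sqrt N(v_1-v_0)$ is bounded in $H_0^1$ and solves the homogeneous equation outside shrinking neighborhoods of $0$. It therefore tends to zero weakly, and strongly in $H^1$ away from $0$. The coefficients of $L_2^h-L_1^h$ vanish at $0$, and $\|t\nabla v_0\|\lesssim N^{-1}$. Hence $L_2^hw=(L_2^h-L_1^h)v_1$ is $o(N^{-1/2})$ in $H^{-1}$. The right side of \eqref{ale} is then $o(N^{-1})$, and $\sigma=0$.
\end{proof}

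We can therefore use the same extensions to $E_0$ for $j=1,2$.

\begin{lemma}\label{green}
If $L_1^h=L_2^h$ in a connected open set $E$ with $E_0\subset E\subset\Omega^e$, then \textup{(G3)} holds.
\end{lemma}

\begin{proof}
Let $f$ be smooth and supported in $E_0$. Replace $G_1f$ inside $\Omega$ by the $L_2^h$-solution with the same trace. The Cauchy data match on $\Gamma_0$, so the result is $G_2f$. By unique continuation, $G_1f=G_2f$ in $E$. Transposing, $G_1^tf=G_2^tf$ in $E_0$ for $f$ supported in $E$. Continue this identity to $E$ and transpose again.
\end{proof}

\begin{lemma}\label{hess}
If $u\in C^{3,\alpha}$ is uniformly convex, then the metric $g=D^2u$ is $C^{2,\alpha}$ in local harmonic coordinates of class $C^{2,\alpha}$, with uniform bounds.
\end{lemma}

\begin{proof}
For smooth $u$ the curvature tensor is $\pm\frac14g^{pq}(u_{ilp}u_{jkq}-u_{ikp}u_{jlq})$; see \cite{Ca}. Mollifications of $u$ thus have metrics bounded in $C^{1,\alpha}$ and curvatures bounded in $C^{0,\alpha}$. In harmonic coordinates, $g^{ab}\partial_{ab}g=-2\,\mathrm{Ric}+Q(g,\partial g)$, with $Q$ quadratic in $\partial g$ \cite{DK}. Apply Schauder estimates and pass to the limit.
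\end{proof}

\section{Transfer of solutions}\label{s3}

Until the end of Section~\ref{s5} we assume the hypotheses of Theorem~\ref{lin}.

\begin{lemma}\label{transfer}
There is $c_1\in(0,1)$ with the following property for all $\rho$ below a fixed bound. If $L_1v=0$ in $B_\rho$, there is a unique $Tv$ with $L_2Tv=0$ in $B_{c_1\rho}$ and $Tv=v$ in $E\cap B_{c_1\rho}$. Moreover $\|Tv\|_{B_{c_1\rho}}\le C\|v\|_{B_\rho}$. The same holds with $(L_1,L_2)$ replaced by $(L_2^t,L_1^t)$.
\end{lemma}

\begin{proof}
We use quantitative Runge approximation, as in \cite{RS}. Scale to $\rho=1$. With a cutoff $\chi$, write $\chi v=G_1f$, where $f=L_1(\chi v)$ is supported in a fixed compact subset $A_0$ of $A=\{1/4<|x|<1\}$. Fix a ball $D\subset A\cap E$. Propagation of smallness gives $\nu>0$ such that solutions of $L_1^tw=0$ in $A$ satisfy
\[
\|w\|_{A_0}\lesssim\epsilon^{-\nu}\|w\|_D+\epsilon\|w\|_A\qquad(0<\epsilon<1).
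\]
By Hahn--Banach there are $f_\epsilon\in L^2(D)$ and $f_\epsilon'\in L^2(A)$, of norms $O(\epsilon^{-\nu}\|v\|)$ and $O(\epsilon\|v\|)$, such that $f-f_\epsilon-f_\epsilon'$ annihilates all these $w$. Take $w=G_1^t\varphi$ with $\varphi$ supported in $B_{1/4}$. We obtain $v=G_1f_\epsilon+O(\epsilon\|v\|)$ in $L^2(B_{1/4})$.

Thus $G_2f_\epsilon$ solves the second equation in $B_{1/4}$, has norm $O(\epsilon^{-\nu}\|v\|)$, and is within $O(\epsilon\|v\|)$ of $v$ in $E\cap B_{1/4}$. Choose $\theta$ with $\theta>\nu(1-\theta)$. Apply \eqref{3b} to $G_2f_\epsilon-G_2f_{\epsilon/2}$, with a small inner ball in $E$ tangent at $0$. It shows that $G_2f_{2^{-i}}$ converges in a fixed ball $B_{c_1}$. Uniqueness follows from unique continuation. The hypotheses used here are invariant under transposition and exchange of the indices.
\end{proof}

\subsection{Normalization}

Choose local solutions $v^0,\dots,v^n$ of $L_1$ that are $C^1$-close to $1,x^1,\dots,x^n$. Use $(v^a/v^0)_a$ as coordinates for $L_1$ and $(Tv^a/Tv^0)_a$ as coordinates for $L_2$, and divide solutions by $v^0$ and $Tv^0$ respectively. These changes agree in $E$, so they preserve (G1)--(G3). In the new coordinates, which we call \emph{affine},
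\begin{equation}\label{aff}
L_j=g_j^{ab}\partial_{ab},\qquad g_j\in C^{1,\alpha},
\end{equation}
and $T$ fixes affine functions. Multiply $L_1$ by a positive function so that $g_1$ is the $C^2$ metric of the hypothesis. Multiply $L_2$ by a positive function so that $e^{ab}=g_2^{ab}-g_1^{ab}$ is trace free for $g_1$. \emph{Theorem~\ref{lin} follows once $e=0$ in a ball of controlled radius.}

For the weighted estimates, pass to the chart in which $g_1$ is $C^2$, normalize $g_1(0)=I$, and magnify by a large factor. After a rotation, $E$ contains $\cB=B(10e_n,10)$. Now apply the Kelvin transform in $\partial\cB$, which preserves the Laplacian up to a factor. Given $\eps>0$, a sufficiently large magnification leads to the following situation in $B_4$:
\begin{itemize}
\item $L_1=g^{ab}\partial_{ab}+b\cdot\nabla+q$, with $\|g-I\|_{C^2}+\|(b,q)\|_{C^{0,\alpha}}\le\eps$;
\item the coefficients of $L_2-L_1$ are bounded pointwise by $C|e|$, and are $O(\eps)$ in the H\"older classes of Theorem~\ref{lin};
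\item $L_1=L_2$ in $B_4\setminus\overline\cB$, which we now call $E$, and (G1)--(G3) hold.
\end{itemize}
By (G2), the constants do not depend on the magnification. We use Lemma~\ref{transfer} again with $\rho\le1$, and put $W=T-I$. Then
\begin{equation}\label{W}
L_2Wv=(L_1-L_2)v\ \text{ in }B_{c_1},\qquad Wv=0\ \text{ in }E\cap B_{c_1}.
\end{equation}
Also $W$ annihilates the solutions that correspond to affine functions.

Put $c_2=c_1^2/16$, $t_0=c_2^2/160$, and
\[
\psi(x)=x_n-|x|^2/40-t_0,\qquad K'=B_{3/2}\cap\{\psi>t_0\}.
\]
On $\overline\cB$ we have $\psi\ge|x|^2/40-t_0$. Hence
\begin{equation}\label{lens}
\psi(0)<0,\qquad\overline\cB\cap\{\psi\le t_0\}\subset B_{c_2}.
\end{equation}

\begin{lemma}\label{far}
If $L_1v=0$ in $B_2$ and $c_1/4\le|y|\le c_1/2$, then $|Wv(y)|+|\nabla Wv(y)|\le C\|v\|_{K'}$.
\end{lemma}

\begin{proof}
Let $Y=\overline\cB\cap\{c_1/8\le|y|\le3c_1/4\}$, a compact subset of $K'$. By \eqref{W} and interior estimates, it suffices to show $\|Tv\|_Y\lesssim\|v\|_{K'}$. Given $\varphi\in L^2(Y)$, write $\int\varphi Tv=\int\varphi_1v$ with $\varphi_1\in L^2(B_1)$ and $\|\varphi_1\|\lesssim\|\varphi\|$. Put $w_1=G_1^t\varphi_1$ and $w_2=G_2^t\varphi$. For $f$ supported in $E\setminus\overline{B_1}$ we have $TG_1f=G_2f$. So $w_1=w_2$ in $E\setminus\overline{B_1}$.

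By the transposed Lemma~\ref{transfer}, $w_2|_E$ continues to $B_{2c_2}$ as a solution of $L_1^t$. We obtain a solution $w$ of $L_1^tw=0$ in $(B_4\setminus\overline{B_1})\cup E\cup B_{2c_2}$, equal to $w_1$ outside $\overline{B_1}$. The complement of this set in $B_4$ is compact in $K'$. Let $\chi$ vanish near that complement and equal $1$ outside a compact subset of $K'$. Since $w_1-\chi w$ has compact support in $B_2$,
\[
\Bigl|\int\varphi_1v\Bigr|=\Bigl|\int vL_1^t(\chi w)\Bigr|\lesssim\|\varphi\|\|v\|_{K'}.\qedhere
\]
\end{proof}

From now on we cut off $L_2-L_1$ in $B_2$, leaving it unchanged in $B_1$. Let $m_j$ be the solution of $L_j^tm_j=0$ in $B_4$ with boundary value $1$. Then $m_j=1+O(\eps)$ in $C^{1,\alpha}$ locally, and the adjoint $L_j'$ for $m_j\,dx$ has the form $g_j^{ab}\partial_{ab}+O(\eps)\nabla$.

\section{Weighted estimates for the transfer}\label{s4}

\subsection{The weight}

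Let $M=B_3$. For $0<s\le1$ define $\omega>0$ by $\omega+s\log\omega=\psi$, and set
\[
r=r_s=\eps_0\Bigl(\frac\omega3\Bigr)^k\Bigl(1-\frac{|x|^2}9\Bigr)^k,\quad\beta=\frac k{\omega+s}+\frac k{1-|x|^2/9},\quad\varphi=-\log r,\quad w=r\beta .
\]
The integer $k\ge200$ will depend only on $n,\alpha$, and $\eps_0$ is small. Since $\nabla\log\omega=\nabla\psi/(\omega+s)$ and $D^2\psi=-I/20$,
\begin{equation}\label{phi}
D^2\varphi\ge c\beta I,\qquad|D^i\varphi|+|D^i\log\beta|\lesssim\beta^i\ \ (i\ge1),\qquad k\le\beta\le r^{-1/k}.
\end{equation}
As $s\to0$, $r_s$ tends to zero where $\psi<0$. It stays bounded below on $B_2\cap\{\psi\ge t_0\}$.

We fix the constants in this order: $k$ and a large $\Lambda=\Lambda(n)$, then small $\eps_0,\eps_1$, and finally $\eps\le\eps_1$. Nothing depends on $s$. Constants in $\lesssim$ are independent of $\eps_0,\eps_1,\eps$, except in the bound for the source in \eqref{Sbound} and its consequences. The decimal exponents below are merely convenient choices.

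Let $\tilde g$ be the mollification of the metric $g$ at the variable scale $\sqrt r$, with an even kernel. Then $|g-\tilde g|\lesssim\eps r$ and $\|\tilde g-I\|_{C^2}\lesssim\eps$. The metric $\gamma=r^{-2}\tilde g$ on $M$ is complete. The formula for a conformal change and \eqref{phi} give
\begin{equation}\label{curv}
-Cw^2\le\sec_\gamma\le-cr^2\beta,\qquad|\nabla^i\mathrm{Rm}_\gamma|\lesssim r^{2+i/2}\quad(i\ge1).
\end{equation}
So $(M,\gamma)$ is a Hadamard manifold of bounded geometry. The functions $r,\beta$ change by bounded factors on its balls of radius $c/w$, and $1/w\gg r^{-0.9}$.

We work on $M\times M$ with the product metric. The index $1$ refers to $x$ and the index $2$ to $y$; thus $r_1=r(x)$ and $r_2=r(y)$. Let $\ell(x,y)$ be the $\gamma$-distance, and let $\cP$ be parallel transport from $y$ to $x$. The set $\{\ell\le r_2^{-0.9}\}$ is the \emph{near region}. There, and in its bounded dilates, $r_1\approx r_2$ and we omit the indices. Put
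\[
\g_j=r_j^2\beta_j\min(\la\ell\ra,r_j^{-0.9}),\qquad\er_j=w_j^2+r_j^{0.05}\g_j .
\]
These will be the sizes of the gain and of the errors. Define $f$ by $f(0)=f'(0)=0$ and $f''(t)=\Lambda\la t\ra^{-3/2}$. Then $f'$ is bounded and $f''\le f'/t$. As functions of $\ell$, put
\[
\Theta=f''+(n-1)f'/\ell,\qquad\Xi=f''^2+(n-1)f'^2/\ell^2 .
\]

\begin{lemma}\label{weight}
There is a smooth function $\Psi=f(\ell)+O(1)$, equal to $f(\ell)$ in the near region, whose Hessian $H=(H_{ij})_{i,j=1,2}$ has the following properties.
\begin{enumerate}
\item[(a)] We have $|\nabla_j\Psi|\lesssim1$, and $|\nabla_j\Psi|\approx1$ for $\ell\ge1$. Also $|H_{jj}|\lesssim r_j^2\beta_j/\g_j$, and
\[
H(V,V)\ge\sum_j\bigl(c\g_j|V_j^\perp|^2-C\er_j|V_j|^2\bigr),
\]
where $V_j^\perp$ is the part of $V_j$ orthogonal to $\nabla_j\Psi$.
\item[(b)] In the near region, $H(V,V)\ge f''|V_1-\cP V_2|^2$ and $|H_{ij}|^2=\Xi+O(\er)$. Moreover $\Delta_j\Psi=\Theta+\vartheta_j$, with $0\le\vartheta_j\lesssim w$ and $|\nabla\vartheta_j|+|\nabla^2\vartheta_j|\lesssim\er$.
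\item[(c)] Outside the near region, $|H_{ij}|^2+|\nabla_i\Delta_j\Psi|+|\Delta_i\Delta_j\Psi|\lesssim(r_ir_j)^{0.6}\lesssim\sqrt{\er_i\er_j}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Step 1: The function $f(\ell)$.} The number $\nabla^2\ell(V,V)$ is the index form of the normal Jacobi field $J$ with end values $V_j^\perp$. It is therefore at least $\int|J'|^2+cr^2\beta|J|^2$. This is at least $|V_1^\perp-\cP V_2^\perp|^2/\ell$. For $\ell\ge1$, restriction to the two end segments of lengths $\frac12\min(\ell,r_j^{-0.9})$ shows that it is also at least $c\sum\g_j|V_j^\perp|^2$. For $\ell\le1$ we have $\g_j\lesssim w^2$. Test fields supported in the end segments give $|\nabla_j^2\ell|\lesssim\max(\ell^{-1},r_j^{0.9})$, and Rauch comparison gives $|\nabla_1\nabla_2\ell|\le1/\ell$. This proves (a) and the first claim of (b) for $f(\ell)$.

For $\ell\le3r^{-0.9}$, Jacobi's equation shows that the Hessian of $\ell^2/2$ differs from $|V_1-\cP V_2|^2$ by $O(\ell^2w^2)$. Differentiate that equation $i\le2$ times with respect to the end points. By \eqref{curv}, the $i$-th derivative of the difference is $O(\la\ell\ra^{2-i}w^2+\ell^2r^{2.5})$. Together with Laplacian comparison this gives (b). It also gives
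\begin{equation}\label{third}
|\nabla^3f(\ell)|+|\nabla^4f(\ell)|\lesssim r^{1.6}\quad\text{where }\ell\approx r^{-0.9}.
\end{equation}

\textbf{Step 2: Smoothing.} Outside the near region, let $\Psi^\sharp$ be the average of $f(\ell)$ at $(x+r_1^{0.7}\zeta_1,y+r_2^{0.7}\zeta_2)$ against an even bump in each $\zeta_j$. In the metric $\gamma$, the displacement maps move points by $O(r_j^{-0.3})$. Their differentials are $I+O(r_j^{-0.3}w_j)$, and their second covariant derivatives are $O(r_j^{-0.3}w_j^2)$.

By Step 1, $\Psi^\sharp=f(\ell)+O(r_1^{0.3}+r_2^{0.3})$. Its Hessian is the average of the pulled back Hessians, up to $O(r_j^{1.6})$ in the diagonal blocks. The direction $\nabla_j\ell$ varies by $O(r_j^{0.6})$ over the averaging region. Hence (a) holds for $\Psi^\sharp$. Further derivatives in the $j$-th variable can be put on the bump, and each gains $r_j^{0.3}$. The diagonal blocks of the Hessian are $O(r_j^{0.9})$, and the mixed block is $O(\min(r_1,r_2)^{0.9})$. Since $\nabla_1\Delta_2$ is a divergence of the mixed block, (c) follows for $\Psi^\sharp$.

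Where $\ell\approx r^{-0.9}$, the gradient and Hessian of $\Psi^\sharp-f(\ell)$ are $O(r^{0.6})$ and $O(r^{1.3})$, by \eqref{third}. We join $f(\ell)$ to $\Psi^\sharp$ by a cutoff in $1\le\ell r_2^{0.9}\le2$. Its derivatives of order $i$ are $O(r^{0.9i})$, so (a) and (c) persist.
\end{proof}

\subsection{A Bochner inequality}

Let $A_j=e^\Psi\Delta_je^{-\Psi}$ and $\tau=w_2/w_1$. Adjoints and integrals refer to the Riemannian volume of $M\times M$. For a real pair $u=(u_1,u_2)$ put
\begin{gather*}
F_1=A_1u_1+A_2u_2,\qquad F_2=\tau A_1^*u_2-\tau^{-1}A_2^*u_1,\qquad\sigma=u_1+u_2,\\
\cQ^2=\|A_1^*u_1\|^2+\|A_2^*u_2\|^2+\|\tau A_1^*u_2\|^2+\|\tau^{-1}A_2^*u_1\|^2,\\
\cN^2=\cQ^2+\sum_j\int(\g_j+w_j^2)u_j^2+\int_{\ell\le r^{-1/2}}\la\ell\ra^{-3/2}\bigl(\sigma^2+|\nabla_1u_2+\cP\nabla_2u_2|^2\bigr).
\end{gather*}
Write $|u|_2=|u|+|\nabla u|+|\nabla^2u|$. Elliptic estimates for $\Delta_1+\Delta_2$ on unit balls give
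\begin{equation}\label{ell}
\sum_j\int w_j^2|u_j|_2^2\lesssim\sum_j\int w_j^2u_j^2+\eps_0\cQ^2,\qquad\int_{\ell\le r^{-1/2}}\g|u|_2^2\lesssim\cN^2 .
\end{equation}
Let $\tilde F_1,\tilde F_2$ be obtained from $F_1,F_2$ by adding to each of $A_j$ and $A_j^*$ a second order operator in the $j$-th variable with coefficients $O(w_j)$.

\begin{proposition}\label{bochner}
If $u\in H^2_{\rm loc}$, $\sum\int w_j^2u_j^2<\infty$, $\tilde F_1\in L^2$ and $\tilde F_2=0$, then $\cN<\infty$ and
\[
\cN^2\lesssim\|\tilde F_1\|^2+\int_{\ell\le r^{-0.01}}w^2u_2^2 .
\]
\end{proposition}

\begin{proof}
First let $u$ be any smooth compactly supported pair. Put
\[
U_j=\nabla_ju_j-u_j\nabla_j\Psi,\qquad\cR=\sum_j\int\er_j(u_j^2+|\nabla_ju_j|^2).
\]

\textbf{Step 1: The identity.} Expanding the squares gives
\begin{equation}\label{id}
\|F_1\|^2+\|F_2\|^2=\cQ^2+\mathcal L,\qquad\mathcal L=\sum_{i,j}\la[A_i^*,A_j]u_j,u_i\ra .
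\end{equation}
In flat space, write $a_\mu=\partial_\mu-\Psi_\mu$. Then $[a_\mu^*,a_\nu]=2\Psi_{\mu\nu}$, and
\[
[a_\mu^{*2},a_\nu^2]=8a_\mu^*\Psi_{\mu\nu}a_\nu+4a_\mu^*\Psi_{\mu\nu\nu}+4\Psi_{\mu\mu\nu}a_\nu+2\Psi_{\mu\mu\nu\nu}-8\Psi_{\mu\nu}^2 .
\]
On $M\times M$ the same computation applies for $i\ne j$. For $i=j$, Rellich's identity gives
\begin{equation}\label{rel}
\la[A_j^*,A_j]v,v\ra=\int8H_{jj}(\nabla v,\nabla v)+\bigl(8H_{jj}(\nabla\Psi,\nabla\Psi)-2\Delta_j^2\Psi\bigr)v^2 .
\end{equation}
Since $\Div H_{jj}=\nabla_j\Delta_j\Psi+\mathrm{Ric}(\nabla_j\Psi)$, this agrees with the flat formula up to the nonnegative term $-8\int\mathrm{Ric}(\nabla_j\Psi,\nabla_j\Psi)v^2$. Therefore
\[
\mathcal L\ge\int8H(U,U)+8\sum_ju_j\,d(\Delta_j\Psi)(U)+\sum_{i,j}\bigl(2\Delta_i\Delta_j\Psi-8|H_{ij}|^2\bigr)u_iu_j .
\]

Let $\eta$ be a cutoff in $\ell r_2^{0.9}$ that equals $1$ below $1/2$ and vanishes above $1$. Set
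\[
\mathsf m=\eta^2f'',\quad I=\int\mathsf m(|\nabla_1\sigma|^2+f'^2\sigma^2),\quad I_0=\int\eta^2f''^2\sigma^2,\quad I_H=\int\eta^2H(U,U).
\]
By Lemma~\ref{weight}(b),(c), the last two terms in the bound for $\mathcal L$ contribute
\[
\int\eta^2\Bigl(8\Theta'\sigma\,d\ell(U)+\bigl(2\Theta''+2(n-1)\Theta'/\ell-8\Xi\bigr)\sigma^2\Bigr)+O(\cR).
\]
The explicit form of $f$ gives, with $C_0=C_0(n)$,
\begin{gather*}
|f'f'''|+|\Xi-f''\Theta|\le C_0\Lambda^{-1}f''f'^2,\qquad\Theta'^2\le C_0\Lambda^{-1}f''(f''^2+f''f'^2),\\
|\Theta''|+|\Theta'|/\ell+|\Delta_1f''|\le C_0\Lambda^{-1}f''^2\quad\text{in the near region}.
\end{gather*}
Also $f''d\ell(U)^2\le H(U,U)$ there. Writing $o(1)$ for constants that tend to zero as $\Lambda\to\infty$, we get
\begin{equation}\label{L}
\mathcal L\ge8\int H(U,U)-8\int\mathsf m\Theta\sigma^2-o(1)(I_H+I+I_0)-C\cR .
\end{equation}

\textbf{Step 2: Control of $\sigma$.} Expand $\int\mathsf m|\nabla_1\sigma+\sigma\nabla_1\Psi|^2\ge0$, integrate the cross term by parts, and use $\Delta_1\Psi\ge nf''$. This gives
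\begin{equation}\label{unc}
nI_0\le(1+o(1))I+C\cR .
\end{equation}
Next, $(A_j^*-A_j)u_j=4\nabla_j\Psi\cdot U_j+(4f'^2+2\Delta_j\Psi)u_j$ in the near region. Summing over $j$,
\[
(4f'^2+2\Theta)\sigma-A_1^*\sigma=A_2^*u_2-A_1^*u_2-F_1-4f'd\ell(U)+O(w|u|).
\]
Multiply by $4\mathsf m\sigma$ and integrate, using
\[
-\la A_1^*\sigma,\mathsf m\sigma\ra=\int\mathsf m|\nabla_1\sigma|^2-\bigl(\mathsf mf'^2+\tfrac12\Delta_1\mathsf m-\nabla_1\mathsf m\cdot\nabla_1\Psi\bigr)\sigma^2 .
\]
On the support of $\eta$, $\tau$ is arbitrarily close to $1$ if $\eps_0$ is small. The Cauchy--Schwarz inequality therefore gives
\begin{multline*}
4\int\mathsf m|\nabla_1\sigma|^2+\int\mathsf m(12f'^2+8\Theta)\sigma^2\le0.99(\cQ^2+8I_H)+8.1\int\mathsf mf'^2\sigma^2\\
+8.2I_0+o(1)(I+I_0)+C(\|F_1\|^2+\cR).
\end{multline*}
By \eqref{unc}, and because $3.9-8.2/n>1.1$ for $n\ge3$,
\[
0.99(\cQ^2+8I_H)\ge8\int\mathsf m\Theta\sigma^2+I-C(\|F_1\|^2+\cR)
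\]
once $\Lambda$ is large. Combine this with \eqref{id}, \eqref{L} and Lemma~\ref{weight}(a):
\begin{equation}\label{perp}
\cQ^2+I+I_0+I_H+\sum_j\int\g_j|\nabla_j^\perp u_j|^2\lesssim\|F_1\|^2+\|F_2\|^2+\cR .
\end{equation}
Since $\nabla_1u_2+\cP\nabla_2u_2=\nabla_1\sigma-\sigma\nabla_1\Psi-(U_1-\cP U_2)$, the left side controls the last integral in $\cN^2$.

\textbf{Step 3: The full gain.} We have $|\nabla_j\g_j|+\g_j|H_{jj}|\lesssim w_j^2$. Pair $A_j^*u_j$ with $\g_ju_j$ and with $\g_j\nabla_j\Psi\cdot\nabla_ju_j$, and integrate by parts. We find that
\[
\int\g_j\bigl(|\nabla_ju_j|^2-|\nabla_j\Psi|^2u_j^2\bigr)\quad\text{and}\quad\int\g_j(\nabla_j\Psi\cdot\nabla_ju_j)^2
\]
are both $O(\cQ^2+\cR)$. For $\ell\ge1$ we have $|\nabla_j\Psi|\approx1$, and for $\ell\le1$ we have $\g_j\lesssim w_j^2$. So $\nabla_j^\perp u_j$ in \eqref{perp} can be replaced by $(u_j,\nabla_ju_j)$. The part $r_j^{0.05}\g_j$ of $\cR$ is then absorbed. The other part, and the differences $F_i-\tilde F_i$, are estimated by \eqref{ell}. Hence
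\begin{equation}\label{pre}
\cN^2\lesssim\|\tilde F_1\|^2+\|\tilde F_2\|^2+\sum_j\int w_j^2u_j^2 .
\end{equation}

\textbf{Step 4: General $u$.} Apply \eqref{pre} to $\chi^2u$, where $\chi$ is a product of cutoffs at small Euclidean distance from $\partial M$. Its derivatives in the $j$-th variable are $O(w_j)$. The commutators are bounded by $\sum w_j(\chi|\nabla u_j|+|u_j|)$. By interpolation and \eqref{ell}, they are absorbed up to the last term of \eqref{pre}. Fatou's lemma gives \eqref{pre} for $u$.

Finally, $w_j^2\ll\g_j$ where $\ell\ge r_2^{-0.01}$. In the remaining region we use $u_1=\sigma-u_2$ and $w^2\ll\la\ell\ra^{-3/2}$. This reduces the last term of \eqref{pre} to the one stated.
\end{proof}

\subsection{Minimal kernels}

Assume for the rest of this section that
\begin{equation}\label{boot}
|e|\le\eps_1r\quad\text{in }B_2 .
\end{equation}
Let $\chi\in C_c^\infty(B_{c_1/2})$ equal $1$ on $B_{c_1/4}$. For solutions $v$ of $L_1v=0$ in $B_2$,
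\[
L_2(\chi Wv)(y)=\chi(L_1-L_2)v(y)+[L_2,\chi]Wv(y)=\int S(x,y)v(x)m_1(x)\,dx .
\]
We choose $S=S_a+S_b$ as follows, taking representatives of least norm. By Schauder estimates, the first term is represented by $S_a(\cdot,y)$ supported in $B(y,r(y))$, with $L^2(dx)$ norm $\lesssim|e|r^{-2-n/2}$. This representation is valid for all solutions in that ball. By Lemma~\ref{far}, the second term is represented by $S_b(\cdot,y)$, supported in $K'$ and bounded in $L^2$. It vanishes unless $y\in K'$ and $|y|\ge c_1/4$.

Represent $\chi Wv(y)$ in the same way by a kernel $K_2(\cdot,y)\in L^2(B_2)$ of least norm. It is $C^2$ in $y$. The function $S-L_2K_2$ annihilates all solutions in $B_2$, so it equals $L_1'K_1$ with $K_1(\cdot,y)\in H_0^2(B_2)$. After extension by zero we have, on $M\times M$,
\begin{equation}\label{K}
L_1'K_1+L_2K_2=S,\qquad\int K_2(x,y)v(x)m_1\,dx=\chi Wv(y)\quad\text{if }L_1v=0\text{ in }B_4 .
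\end{equation}
Here $L_1'$ acts in $x$ and $L_2$ acts in $y$. With $\mathsf t=r_2^{n/2-1}\beta_2^{-1/2}$, put
\[
u_1=e^\Psi r_1^{n-2}r_2^2\mathsf tK_1,\qquad u_2=e^\Psi r_1^n\mathsf tK_2,\qquad N(y)^2=\int e^{2\Psi}r_1^nK_2^2\,dx .
\]
Then $\int w_2^2u_2^2\approx\int\beta N^2dy$. The first equation of \eqref{K} becomes
\[
\tilde F_1:=\tilde A_1u_1+\tilde A_2u_2=e^\Psi r_1^nr_2^2\mathsf tS,
\]
where $\tilde A_1=e^\Psi r_1^nL_1'r_1^{2-n}e^{-\Psi}$ and $\tilde A_2=e^\Psi\mathsf tr_2^2L_2\mathsf t^{-1}e^{-\Psi}$. These operators commute. They differ from $A_j$ by operators with coefficients $O(w_j)$. On the support of $S$ the weight $\Psi$ is bounded uniformly in $s$, and $r$ is bounded below on $K'$. By \eqref{boot},
\begin{equation}\label{Sbound}
\|\beta_2^{1/2}\tilde F_1\|\le C(\eps_0).
\end{equation}

Now minimize $\sum\int w_j^2u_j^2$, for the measure $r_1^{-n}r_2^{-n}m_1m_2\,dx\,dy$, over the closure of the set
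\[
\{u+(\tilde A_2\theta,-\tilde A_1\theta):\theta\in C_c^\infty(M\times M)\}.
\]
We keep the notation $u,K_j,N$ for the minimizer. Both identities in \eqref{K} are preserved. The Euler--Lagrange equation is
\[
\tilde F_2:=\tau\tilde A_1^\dagger u_2-\tau^{-1}\tilde A_2^\dagger u_1=0,
\]
where $\dagger$ is the adjoint for this measure. By the choice of $m_j$, the operators $\tilde A_j^\dagger$ differ from $A_j^*$ by operators with coefficients $O(w_j)$. The system $(\tilde F_1,\tilde F_2)$ is elliptic with Lipschitz principal part, so $u\in H^2_{\rm loc}$. Thus Proposition~\ref{bochner} applies.

\subsection{The estimate near the diagonal}

\begin{proposition}\label{low}
Under \eqref{boot}, the minimizer satisfies $\cN^2+\int N^2dy\le C(\eps_0)$.
\end{proposition}

\begin{proof}
By Proposition~\ref{bochner} and \eqref{Sbound}, it suffices to prove, for some $c>0$,
\begin{equation}\label{lowgoal}
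\int_{\ell\le r^{-0.01}}w^2u_2^2\lesssim\|\beta_2^{1/2}\tilde F_1\|^2+(\eps_1^2+\eps_0^c)\cN^2 .
\end{equation}

\textbf{Step 1: Coordinates.} Write $r=r(y)$, $\mathsf e=\tilde g^{-1/2}$ and $x=y+\mathsf e(y)\xi$, with $\xi=rz$. For $|z|\le2r^{-0.03}$, the metric $\gamma$ is $dz^2+O(w\la z\ra)$, and $\Psi-f(|z|)=O(w\la z\ra^2)$. Both estimates may be differentiated twice in $z$. Put
\[
\|K\|_y^2=\int_{|z|\le2r^{-0.03}}e^{2f(|z|)}|r^nK|^2\,dz .
\]
In this region, the measure $u_2^2\,dV_\gamma\,dV_\gamma$ is comparable to the integrand of $\|K_2\|_y^2$ times $r^{-2}\beta^{-1}dy$. By the definition of $\cN$ and \eqref{ell}, the function
\begin{multline*}
\sN(y)=\beta^{1/2}N(y)+\sum_{j}\sum_{i\le2}\|\la z\ra^{1/2}r^iD^iK_j\|_y\\
+r^{0.1}\|\partial_yK_2\|_y+r^{-0.8}\|e^{-2f}\Delta_z(e^{2f}K_2)\|_y
\end{multline*}
satisfies $\int\sN^2dy\lesssim\cN^2$. Here $D$ denotes derivatives in $(x,y)$, while $\partial_y$ is taken at fixed $\xi$. The third term comes from $\nabla_1u_2+\cP\nabla_2u_2$, and the fourth from $A_1^*u_2$.

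\textbf{Step 2: Moments.} Let $\mathcal H_m$ be the space of harmonic homogeneous polynomials of degree $m$, with the inner product $\la p,p'\ra=p(\partial)p'$. Define $n_m$ by $\int e^{-2f}p^2dz=n_m^2|p|^2$ on $\mathcal H_m$. The radial measure $t^{2m+n-1}e^{-2f(t)}dt$ is concentrated on $t\approx m+1$, with exponential tails, since $f'\approx1$ for $t\ge1$. Consequently $n_{m+1}^2\approx(m+1)n_m^2$. Also, inserting $\la z\ra^{\pm1}$ in the integral multiplies it by a factor comparable to $(m+1)^{\pm1}$.

Let $\eta$ be a radial cutoff in $r^{0.03}z$. Define $c_m(y)\in\mathcal H_m$ and $\hat c_m$ by
\[
\la c_m,p\ra=\int\eta K_2\,p(\xi)\,d\xi,\qquad\hat c_m=r^{-m}c_m/n_m .
\]
The $\hat c_m$ are the orthonormal coefficients of the projection of $\kappa=e^f\eta r^nK_2$ onto $\ker A_0^*$, where $A_0=e^f\Delta_ze^{-f}$ on $\R^n$. We only use $m\le3r^{-0.02}$. For these $m$, terms containing derivatives of $\eta$ are exponentially small in $r^{-0.03}$, and we omit them. Summing over this range,
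\begin{equation}\label{mom}
\sum(\beta+m)|\hat c_m|^2\lesssim\sN^2,\qquad\sum|r^{-m}\nabla c_m/n_m|^2\lesssim r^{-0.2}\sN^2 .
\end{equation}
Moreover, $W$ annihilates a positive Lipschitz solution, and $m_1$ is Lipschitz. So \eqref{K} gives $|\hat c_0|\lesssim r\sN$.

The flat versions of \eqref{rel} and \eqref{unc} give $\|A_0\theta\|\gtrsim\|\la z\ra^{-3/4}\theta\|$ for $\theta\in C_c^\infty$. By duality, the part of $\kappa$ orthogonal to $\ker A_0^*$ has norm
\[
\lesssim\|\la z\ra^{3/4}A_0^*\kappa\|\lesssim r^{0.02}\sN .
\]
The larger contribution here comes from the derivative of $\eta$. The degrees $m>r^{-0.02}$ have exponentially small mass in $|z|\le2r^{-0.01}$. Hence
\begin{equation}\label{red}
\int_{\ell\le r^{-0.01}}w^2u_2^2\lesssim\int\beta\sum_{1\le m\le r^{-0.02}}|\hat c_m|^2\,dy+\eps_0^c\cN^2 .
\end{equation}

\textbf{Step 3: The moment equations.} Write $\mathsf e_b=\mathsf e_b^a\partial_{y_a}$ and $\Delta'=\tilde g^{ab}\partial_{y_a}\partial_{y_b}$. In the variables $(\xi,y)$, equation \eqref{K} reads
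\[
\Delta'K_2-2\sum_b\mathsf e_b\partial_{\xi_b}K_2+\Delta_\xi(K_1+K_2)=S+S'.
\]
The error $S'$ has second order coefficients $O(\eps|\xi|+\eps_1r)$ and lower order coefficients $O(\eps)$. Thus $\|\la z\ra^{-1/2}rS'\|_y\lesssim\eps_1\sN$. Test with $\eta p$, where $p\in\mathcal H_{m+1}$:
\begin{equation}\label{chain}
\Delta'c_{m+1}+2X^0c_m=r^mn_{m+1}\mathsf s_{m+1},\qquad\sum_m\frac{|\mathsf s_{m+1}|^2}{m+1}\lesssim\|rS\|_y^2+\eps_1^2\sN^2 .
\end{equation}
Here $X^0c$ is the harmonic part of $\sum\zeta_b\mathsf e_bc(y,\zeta)$. Note that $\int\|rS\|_y^2dy\lesssim\|\beta_2^{1/2}\tilde F_1\|^2$.

Regard $c_m$ as a trace-free symmetric tensor in the frame $\mathsf e$. Let $X_+$ be the trace-free symmetrized covariant derivative for $\tilde g$. Then $X_+=X^0+O(\eps m^{3/2})$.

\textbf{Step 4: The Pestov identity.} For a compactly supported spherical harmonic $c$ of degree $m$ on the unit sphere bundle, one has \cite[\S3]{PSU}
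\[
(2m+n-1)\|X_+c\|^2=(2m+n-3)\|X_-c\|^2+\|\nabla^hc\|^2-(R\nabla^vc,\nabla^vc).
\]
In our norms it implies $\int|X_+c|^2\ge m^2\int\varkappa|c|^2$ if the sectional curvature is at most $-\varkappa\le0$. On contravariant tensors, $X_+$ is multiplied by $e^{-2\lambda}$ when the metric is multiplied by $e^{2\lambda}$. Take $\lambda=2m\varphi/(2m+n-2)$. As in \eqref{curv}, the new curvature is at most $-c\beta e^{-2\lambda}$. Therefore
\begin{equation}\label{pes}
m^2\int\beta r^{-2m}|c|^2dy\lesssim\int r^{-2m}|X_+c|^2dy\qquad(m\ge1).
\end{equation}
Compact support can be dropped when both sides are finite. To see this, multiply the weight $r^{-m}$ by $d/(d+t)$, where $d=1-|y|^2/9$ and $t>0$. The convexity in \eqref{phi} is retained, and cutoffs at $\partial M$ now produce vanishing errors. Then let $t\to0$.

Let $J$ be mollification of the components at the scale $\sqrt r$. Let $\chi_m$ be a cutoff equal to $1$ where $m\le r^{-0.02}$ and to $0$ where $m\ge2r^{-0.02}$. Apply \eqref{pes} to $\chi_mJc_m$, divide by $m^2n_m^2$, and sum over $m$. The weights $r^{-m}$ change by bounded factors at the mollification scale. By \eqref{mom} and \eqref{chain}, the squared contributions are as follows.
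\begin{itemize}
\item The terms $\mathsf s_{m+1}$ give $\lesssim\int\|rS\|_y^2dy+\eps_1^2\cN^2$.
\item The difference $X_+-X^0$ gives $\lesssim\eps^2\int\sum m|\hat c_m|^2\lesssim\eps^2\cN^2$.
\item The derivative of $\chi_m$ gives $\lesssim\int\sum_{m\approx r^{-0.02}}m^{-1}\beta^2|\hat c_m|^2\lesssim\eps_0^c\cN^2$.
\item The terms $J\Delta'c_{m+1}$ and $[X^0,J]c_m$, and the replacement of $Jc_m$ by $c_m$ on the left, each contain one derivative of a moment and a factor $O(r^{0.4})$. They give $\lesssim\int r^{0.6}\sN^2\lesssim\eps_0^c\cN^2$.
\end{itemize}
With \eqref{red} this proves \eqref{lowgoal}.
\end{proof}

\section{Local uniqueness for the linearized problem}\label{s5}

We now convert the integral bound for the kernel into a pointwise bound for $e$.

\begin{lemma}\label{feed}
There is $\delta=\delta(n,\alpha)>0$ with the following property. Let $L_j$ be uniformly elliptic operators of the form \eqref{aff}, with bounded $C^{1,\alpha}$ norms and with $e$ trace free for $g_1$. Let $r$ be a small number, $\rho_0=r^{1-\delta}$ and $D=B(y_0,r^\delta)$, and suppose that $|e|\lesssim r$ in $D$. Suppose that a linear operator $\cK$ satisfies, for almost every $y\in D$:
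\begin{enumerate}
\item[(K1)] $|\cK v(y)|\le N(y)\sup_{B(y,\rho_0)}|v|$, where $\|N\|_{L^2(D)}\lesssim1$;
\item[(K2)] $|L_2\cK v(y)+e^{ab}\partial_{ab}v(y)|\le r^{10}\sup_{B(y,2\rho_0)}|v|$ if $L_1v=0$ in $B(y,2\rho_0)$;
\item[(K3)] $|\cK v(y)|\le r^{10}$ for $v=1,x^1,\dots,x^n$.
\end{enumerate}
Then $|e(y_0)|\lesssim r^{1+\alpha/4}$.
\end{lemma}

\begin{proof}
Normalize $g_1^{ab}(y_0)=\delta^{ab}$. Fix a large finite exponent $q$ and an integer $m_*\ge1/\delta$. For $\rho\ge2\rho_0$, let $N_\rho(y)$ be the supremum of $|\cK v(y)|$ over solutions in $B(y,\rho)$ that are bounded by $1$. Let $\bar N(y)$ be $1$ plus the average of $N_\rho$ over $B(y,20\rho)$. If $v$ is a solution bounded by $1$ in $B(y,6\rho)$, then (K2) and interior estimates bound $\cK v$ by $C\bar N(y)$ in the scale invariant $W^{2,q}$ norm on $B(y,2\rho)$. Error terms below are measured in these local averaged norms.

\textbf{Step 1: A system for the moments.} Cover $D$ by balls $B(y_i,\rho)$ with bounded overlap, and take a partition of unity $\eta_i$. Let $P_iv$ be the solution of $L_1$ in $B(y_i,8\rho)$ with the boundary values of $v$. Put $\mathsf e_i=(g_1^{ab}(y_i))^{1/2}$. For $p\in\mathcal H_m$ and $m\le m_*+1$, define
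\[
\la d_m^i(y),p\ra=\cK\bigl(P_i[p(\mathsf e_i^{-1}(\cdot-y)/\rho)]\bigr)(y),\qquad d_m=\sum_i\eta_id_m^i .
\]
The operator $P_i$ changes these polynomials by $O(\rho)$. Hence $d_m^i=O(\bar N)$, and $d_m^i-d_m^j=O(\rho\bar N)$ on overlaps, with two scaled derivatives. Apply (K2), freeze the coefficients at $y_i$, and use the product rule as in \eqref{chain}. After summation over $i$,
\[
\rho\Delta'd_{m+1}+2X^0d_m=O(\bar N),\qquad-1\le m\le m_*,\quad d_{-1}=0 .
\]
Here $\Delta'$ and $X^0$ are formed with $g_1$. Their coefficients are constant up to $O(r^\delta)$.

Put $\rho'=\rho r^{-\delta}$ and $d_m'=r^{\delta m}d_m$. Then $\rho'\Delta'd'_{m+1}+2X^0d'_m=O(r^{-\delta}\bar N)$. The top term $\rho'\Delta'd'_{m_*+1}$ is $O(r^{\delta m_*}\rho^{-1}\bar N)=O(\bar N)$. This leaves a system for $d'=(d'_0,\dots,d'_{m_*})$. Its constant coefficient symbol is
\[
-\rho'|\xi|^2+2iZ_\xi:\ \bigoplus_{m\le m_*}\mathcal H_m\to\bigoplus_{m\le m_*+1}\mathcal H_m,
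\]
where $Z_\xi p$ is the harmonic part of $(\xi\cdot\zeta)p$. For $|\xi|=1$, the map $-\lambda+2i(1-\lambda)Z_\xi$ is injective for all $\lambda\in[0,1]$. Indeed, it is triangular if $\lambda>0$, and $|\zeta|^2$ does not divide $(\xi\cdot\zeta)p$ for harmonic $p\ne0$. By compactness and Mikhlin's theorem, the system controls $\|\nabla d'\|_{L^p}+\rho'\|D^2d'\|_{L^p}$, uniformly in $\rho'$.

Let $D'$ be a ball concentric with $D$ and of comparable radius. Insert a cutoff and absorb the $O(r^\delta)$ perturbation. We obtain
\begin{equation}\label{Lp}
\|\nabla d'\|_{L^p(D'/2)}\lesssim r^{-2\delta}\bigl(1+\|N_\rho\|_{L^p(D')}\bigr),\qquad2\le p\le q .
\end{equation}

\textbf{Step 2: Higher integrability.} Let $v$ be a solution bounded by $1$ in $B(y,\rho')$. In the concentric half ball it is within $O(\rho')$ of a solution of the frozen equation. Expand the latter to degree $m_*$. On $B(y,10\rho)$ the remainder is $O(r^{\delta m_*})=O(\rho')$. Therefore
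\[
N_{\rho'}(y)\lesssim|d'(y)|+\rho'\bar N(y).
\]
Let $1/p'=1/p-1/(2n)$. Young's inequality bounds $\|\rho'\bar N\|_{L^{p'}}$ by $C(1+\|N_\rho\|_{L^p})$. With \eqref{Lp} and Sobolev's inequality,
\[
\|N_{\rho'}\|_{L^{p'}(D'/2)}\lesssim r^{-3\delta}\bigl(1+\|N_\rho\|_{L^p(D')}\bigr).
\]
Start from $p=2$ and $\rho=2\rho_0$. After $n$ steps we reach $p=\infty$. Apply \eqref{Lp} once more with $p=q$. For some $C_n$ depending only on $n$, and some $\rho\le r^{1-C_n\delta}$, we have
\begin{equation}\label{sup}
\|N_\rho\|_{L^\infty}+\|\nabla d_2\|_{L^q}\lesssim r^{-C_n\delta}
\end{equation}
on a fixed fraction of $D$. We allow $C_n$ to increase below.

\textbf{Step 3: Recovery of $e$.} Put $\rho_*=r^{2/(2+\alpha)}$, so that $\rho\ll\rho_*\ll r^\delta$. Let $Q\in\mathcal H_2$ have unit norm. Let $v$ solve $L_1v=0$ in $B(y_0,3\rho_*)$ with boundary values $Q(x-y_0)$. Then $D^2v=D^2Q+O(\rho_*)$. For $y\in B(y_0,\rho_*)$, the function $v$ on $B(y,10\rho)$ is the sum of an affine function, $Q(x-y)$, and a remainder $O(\rho^2\rho_*)$. By (K3) and \eqref{sup},
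\[
\cK v(y)=\rho^2\la d_2(y),Q\ra+O(r^{2-C_n\delta}\rho_*).
\]
By Morrey's inequality, the oscillation of $\cK v$ on $B(y_0,\rho_*)$ is $O(r^{2-C_n\delta}\rho_*^{1-n/q})$.

Average (K2) against an even bump at the scale $\rho_*$. The average of $e$ is $e(y_0)+O(\rho_*^{1+\alpha})$. In $L_2\cK v$, integrate the frozen part by parts twice, and bound the rest by the interior $H^2$ estimate. This gives
\[
|e^{ab}(y_0)\partial_{ab}Q|\lesssim r^{2-C_n\delta}\rho_*^{-1-n/q}+\rho_*^{1+\alpha}+r\rho_*\lesssim r^{1+\alpha/3-C_n\delta-n/q}.
\]
Choose $\delta$ small and $q$ large. Since $e(y_0)$ is trace free, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lin}]
Fix $k\ge\max(200,2/\delta)$. The quantity $\sup_{B_2}|e|/r_s$ is continuous in $s$. It is smaller than $\eps_1$ at $s=1$ if $\eps$ is small. Suppose that it equals $\eps_1$ for some $s$, and let $y_0$ be a point where this value is attained. Then \eqref{boot} holds, and $r=r_s(y_0)\lesssim\eps/\eps_1$. For small $\eps$ this forces $\psi(y_0)<t_0$. Hence $y_0\in B_{c_2}$ by \eqref{lens}, and $S_b=0$ for $y$ near $y_0$. By \eqref{phi}, $r_s\approx r$ on balls of radius $O(r^\delta)$ about $y_0$.

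Take the minimal kernels, and define
\[
\cK v(y)=\int K_2(x,y)\,\eta\bigl((x-y)/r^{1-\delta}\bigr)v(x)m_1(x)\,dx,
\]
where $\eta$ is a cutoff to a fixed small ball. Since $\int e^{-2\Psi}dV_\gamma(x)\lesssim1$, Proposition~\ref{low} gives (K1).

Where $\eta$ is not locally constant, $\ell\approx r^{-\delta}$ and $u$ solves a homogeneous, uniformly elliptic system. Proposition~\ref{low} and interior estimates show that $K_j$ and $DK_j$ are $O(e^{-cr^{-\delta}})$ there. Integration by parts in the first equation of \eqref{K} gives (K2).

Let $v$ correspond to an affine function. Then $Wv=0$, so the second equation of \eqref{K} shows that $\cK v$ is exponentially small in $L^2$. The same is true of $L_2\cK v$ in $L^\infty$, and (K3) follows from interior estimates.

These three properties are unchanged, apart from constants, when we return to the magnified affine coordinates. Lemma~\ref{feed} gives
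\[
\eps_1r=|e(y_0)|\le C(\eps_0)r^{1+\alpha/4},
\]
which is impossible if $\eps$ is small. So $|e|\le\eps_1r_s$ for every $s$. Letting $s\to0$ gives $e=0$ in $B_2\cap\{\psi<0\}$, a fixed neighborhood of $0$. All choices depended only on the bounds in the hypotheses.
\end{proof}

\section{Uniqueness results for the nonlinear problem}\label{s6}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $O$ be the relatively open set of $x\in\Omega\cup\Gamma_0$ such that $\Phi_1=\Phi_2$ near $x$ and $a_1=a_2$ near $j^1\Phi_1(x)$. We prove that $x_0\in O$ in each of two cases.
\begin{enumerate}
\item[(I)] $x_0\in\Gamma_0$.
\item[(II)] Case (I) has been settled, $O_0$ is the component of $O$ containing $\Gamma_0$, and $x_0\in\Omega$ lies on the boundary of a ball contained in $O_0\cap\Omega$.
\end{enumerate}
Since $\Omega$ is connected, this gives $\Omega\subset O$.

\textbf{Step 1: The linear gauges.} By Lemma~\ref{jets}, choose a finite dimensional space $X\subset C_c^{3,\alpha}(\Gamma)$ such that the $v_1^k$, $k\in X$, realize all admissible $2$-jets at $x_0$ for $h=0$. We consider small $h\in X$.

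In case (I), apply Theorem~\ref{lin} at $x_0$ with $E$ the cap, using Lemmas~\ref{green} and~\ref{hess}. In case (II), take for $E$ a slightly smaller concentric ball. It is joined to the cap by a connected open set on which $a_1=a_2$ in a uniform neighborhood of the background jet. For small $h$, unique continuation from $\Gamma$ gives $u_1^h=u_2^h$ on the part of that set in $\Omega$. So Lemma~\ref{green} and Theorem~\ref{lin} apply at a point of $\partial E$. The radius $c$ in that theorem is independent of $h$ and of how closely $E$ approximates the original ball. We fix $c$ small first, and then $E$.

In both cases we obtain a ball $D$ of radius $c$, with $x_0\in D/2$, and gauges $F_h,\mu_h$ on $D$. They are bounded in $C^{2,\alpha}$, and trivial on a ball of radius $c/4$ in $D$. On $D\cap\Omega$,
\begin{equation}\label{gauge}
v_2^k\circ F_h=\mu_hv_1^k\quad(k\in X),\qquad DF_h^T(D^2u_2^h\circ F_h)DF_h=\lambda_hD^2u_1^h,\quad\lambda_h>0 .
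\end{equation}
The first identity holds by unique continuation, from $\Gamma_0$ in case (I) and from $E$ in case (II).

\textbf{Step 2: Lipschitz dependence on $h$.} We have $DF_h=I+O(c)$. Let $\mathcal DV$ be the trace-free symmetric part of $DV$ with respect to $D^2\Phi_1(x_0)$. Normalize the determinants in the second identity of \eqref{gauge}, and subtract the identities for $h$ and $h'$. For $V=F_h-F_{h'}$ this gives
\[
|\mathcal DV|\le o(1)|DV|+C|V|+C|h-h'|,
\]
where $o(1)$ is small with $c,h,h'$. In case (I), $V=0$ in the cap.

For $n\ge3$ the conformal Korn inequality \cite{Re} gives $\|DV\|_{L^p(D)}\le C\|\mathcal DV\|_{L^p(D)}$, $1<p<\infty$, for fields that vanish on a subball of comparable radius. Taking $p>n$, we obtain
\begin{equation}\label{lip}
\|F_h-F_{h'}\|_{L^\infty(D)}\le Cc|h-h'|,
\end{equation}
with $C$ independent of $c$.

\textbf{Step 3: A contact transformation.} Near $(x_0,0)$ put
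\[
J(x,h)=j^1u_1^h(x),\qquad\tilde J(x,h)=j^1u_2^h(F_h(x)),\qquad\theta=dz-p\cdot dx .
\]
Then $J$ is a $C^1$ submersion and $\tilde J$ is Lipschitz. The value of $J^*\theta$ on a vector $(\xi,k)$ is $v_1^k(x)$. So \eqref{gauge} says that $\tilde J^*\theta=\mu J^*\theta$ almost everywhere.

Choose $C^1$ coordinates $(\mathsf j,t)$ in which $J$ is the projection onto $\mathsf j$. For Lipschitz maps, $d(\tilde J^*\theta)=\tilde J^*d\theta$ in distributions. Hence, for each fiber coordinate $t_i$,
\[
\iota_{\partial_{t_i}}\tilde J^*d\theta=\iota_{\partial_{t_i}}d(\mu\theta)=(\partial_{t_i}\mu)\,\theta .
\]
Thus $\tilde J_*\partial_{t_i}$ lies in $\ker\theta$ and is $d\theta$-orthogonal to $\tilde J_*(\ker J^*\theta)$, almost everywhere. The latter space is all of $\ker\theta$. Indeed, it contains the tangent space of the graph of $j^1u_2^h$. Modulo that space, it contains the vertical vectors $\nabla v_2^k(F_h(x))=\mu DF_h^{-T}\nabla v_1^k(x)$ for all $k$ with $v_1^k(x)=0$, and these are arbitrary. Since $d\theta$ is nondegenerate on $\ker\theta$, we get $\partial_{t_i}\tilde J=0$.

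So $\tilde J=\mathcal T\circ J$ for a Lipschitz map $\mathcal T=(F,Z,P)$ with $dZ=P\cdot dF$. We may take its domain to be $\{j^1l(x):x\in D_0,\ l\in\mathcal A\}$. Here $D_0$ is a small ball about $x_0$, intersected with $\overline\Omega$, and $\mathcal A$ is a convex neighborhood of the tangent affine function of $\Phi_1$ at $x_0$.

\textbf{Step 4: The differential of $\mathcal T$.} Fix a point $\mathsf j$ of differentiability. In the frames $(\partial_x+p\partial_z,\partial_p)$, write the restriction of $d\mathcal T$ to $\ker\theta$ as
$\left(\begin{smallmatrix}\mathsf A&\mathsf B\\\mathsf C&\mathsf D\end{smallmatrix}\right)$.
If $J(x,h)=\mathsf j$ and $S=D^2u_1^h(x)$, differentiation in $x$ gives
\[
\mathsf A+\mathsf BS=DF_h,\qquad\mathsf C+\mathsf DS=(D^2u_2^h\circ F_h)DF_h .
\]
By \eqref{lip}, $\mathsf B=O(c)$, so $\mathsf A$ is invertible. By \eqref{gauge},
\begin{equation}\label{alg}
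(\mathsf A+\mathsf BS)^T(\mathsf C+\mathsf DS)\in\R S .
\end{equation}
By the choice of $X$, these matrices $S$ fill an open subset of the connected analytic hypersurface $\{S>0:\det S=a_1(\mathsf j)\}$. So \eqref{alg} holds on the whole hypersurface.

Let $S_0\ge0$ have rank $n-1$ and unit kernel vector $\xi$. Insert $S=tS_0+c't^{1-n}\xi\otimes\xi$, with the appropriate $c'>0$, and let $t\to\infty$. We get $S_0\mathsf B^T\mathsf DS_0\in\R S_0$. Thus the bilinear form $\mathsf B^T\mathsf D$ on $\xi^\perp$ is proportional to every positive definite form on $\xi^\perp$. Since $n\ge3$, it vanishes there. Any two vectors lie in some $\xi^\perp$, so $\mathsf B^T\mathsf D=0$.

Multiplying \eqref{alg} by $S^{-1}$ on both sides, the same argument gives $\mathsf A^T\mathsf C=0$. Hence $\mathsf C=0$. Then $\mathsf D$ is invertible, and so $\mathsf B=0$.

\textbf{Step 5: $\mathcal T$ is the identity.} From $\mathsf B=0$ and $dZ=P\cdot dF$, the map $(F,Z)$ depends only on $(x,z)$. From $\mathsf C=0$, the functions $P$ and $Z-P\cdot F$ are constant along $x\mapsto j^1l(x)$ for each $l\in\mathcal A$. Therefore, if $\mathcal T$ fixes one jet of $l$, then
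\begin{equation}\label{plane}
Z-z=p\cdot(F-x)\quad\text{at every jet }(x,z,p)\text{ of }l .
\end{equation}
If \eqref{plane} holds at $(x,z)$ for an open set of $p$, then $(F,Z)$ fixes $(x,z)$. If $(F,Z)$ fixes an open set, then $dZ=P\cdot dF$ shows that $\mathcal T$ fixes all jets over that set.

In case (I), $\mathcal T$ fixes the jets over $\Gamma_0$, because $F_h=\mathrm{Id}$ there and the Cauchy data agree. So \eqref{plane} holds for every $l\in\mathcal A$, and $\mathcal T=\mathrm{Id}$.

In case (II), choose $x_1\in O_0$ very close to $x_0$. For $(x,h)$ near $(x_1,0)$ we have $u_1^h=u_2^h$ and $v_1^k=v_2^k$. The map $y\mapsto[v_2^k(y)]_{k\in X}$ into projective space is injective on a fixed neighborhood of $x_0$, by the choice of $X$ and continuity from $O_0$. We may assume that $c$ was small enough for $F_h(D)$ to lie in this neighborhood. So \eqref{gauge} gives $F_h(x)=x$, and $(F,Z)$ fixes a neighborhood of $(x_1,\Phi_1(x_1))$.

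The graph of $\Phi_1$ at $x_1$ is within $O(|x_1-x_0|^2)$ of its tangent plane at $x_0$. Hence, through every point near $(x_0,\Phi_1(x_0))$, there passes an open set of graphs of functions $l\in\mathcal A$ that meet this fixed neighborhood. By \eqref{plane}, $\mathcal T=\mathrm{Id}$ near $j^1\Phi_1(x_0)$.

In both cases, $u_1^h(x)=u_2^h(x)$ for $(x,h)$ near $(x_0,0)$. The two equations give $a_1=a_2$ on the image of $J$, which is a neighborhood of $j^1\Phi_1(x_0)$. Thus $x_0\in O$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Part (i) is immediate. Part (ii) follows by analytic continuation in $(z,p)$ at each fixed $x$. In (iii), the identity
\[
\rho_1^+(x)/\rho_2^+(x)=\rho_1^-(p)/\rho_2^-(p)
\]
holds for independent $(x,p)$ near the connected graph of $\nabla\Phi$. So both sides are equal to one constant along that graph.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Br} R.~M. Brown, \emph{Recovering the conductivity at the boundary from the Dirichlet to Neumann map: a pointwise result}, J. Inverse Ill-Posed Probl. 9 (2001).
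\bibitem{Ca} E. Calabi, \emph{Improper affine hyperspheres of convex type and a generalization of a theorem by K. J\"orgens}, Michigan Math. J. 5 (1958).
\bibitem{CFKU} C.~I. C\^arstea, A. Feizmohammadi, K. Krupchyk and G. Uhlmann, \emph{The anisotropic Calder\'on problem and its linearizations from local boundary measurements}, arXiv:2612.32591.
\bibitem{CG} C.~I. C\^arstea and T. Ghosh, \emph{An inverse source problem for the Monge--Amp\`ere equation from large boundary data}, arXiv:2606.07064.
\bibitem{DK} D. DeTurck and J. Kazdan, \emph{Some regularity theorems in Riemannian geometry}, Ann. Sci. \'Ecole Norm. Sup. 14 (1981).
\bibitem{H1} L. H\"ormander, \emph{$L^2$ estimates and existence theorems for the $\bar\partial$ operator}, Acta Math. 113 (1965).
\bibitem{H2} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators III}, Springer, 1985.
\bibitem{IM} G. Ishikawa and Y. Machida, \emph{Monge--Amp\`ere systems with Lagrangian pairs}, arXiv:1503.01529.
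\bibitem{LL} T. Liimatainen and Y.-H. Lin, \emph{An inverse problem for the Monge--Amp\`ere equation}, preprint, 2025.
\bibitem{L1} Y.-H. Lin, \emph{Gauge rigidity in an inverse problem for the prescribed Gaussian curvature equation}, arXiv:2607.04657.
\bibitem{L2} Y.-H. Lin, \emph{The anisotropic Calder\'on problem for quasilinear elliptic equations with local data}, arXiv:2612.50962.
\bibitem{O} OpenAI, \emph{Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch}, preprint, github.com/openai/math, 2026.
\bibitem{PSU} G.~P. Paternain, M. Salo and G. Uhlmann, \emph{Invariant distributions, Beurling transforms and tensor tomography in higher dimensions}, Math. Ann. 363 (2015).
\bibitem{Re} Yu.~G. Reshetnyak, \emph{Stability Theorems in Geometry and Analysis}, Kluwer, 1994.
\bibitem{RS} A. R\"uland and M. Salo, \emph{Quantitative Runge approximation and inverse problems}, Int. Math. Res. Not. (2019).
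\bibitem{UZ} G. Uhlmann and P. Zimmermann, \emph{Inverse problems for the Monge--Amp\`ere equation: linearization and nonlinear recovery}, arXiv:2606.13939.
\bibitem{UZ2} G. Uhlmann and P. Zimmermann, \emph{Recovery of rough sources in the inverse Monge--Amp\`ere problem}, arXiv:2610.17519.
\end{thebibliography}

\end{document}
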